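\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
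\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}

\title[The common basis complex of the integers]{On the common basis complex of the integers\\ and Steinberg modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rognes conjectured that the common basis complex $\CB_n(R)$ of a Euclidean domain is $(2n-4)$-connected. This is true for fields, false for some number rings, and open for $\Z$, where earlier methods stop at $n$-connectivity. We prove that for every $c$, the complex $\CB_n(\Z)$ is $(n+c)$-connected once $n$ is large. The same holds for the five Euclidean imaginary quadratic rings, three of which violate the original conjecture. We deduce that the syzygies of any fixed order of the Steinberg monoid are generated in bounded rank, and that $H_i(\SL_n(\Z);\St_n(\Z))$ vanishes integrally for $n\gg i$. We also prove Rognes' conjecture in full for the polynomial ring $\F[t]$ over any field.
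\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rognes' connectivity conjecture in large rank}

Let $R$ be a PID. The \emph{common basis complex} $\CB_n(R)$ has one vertex for each summand of $R^n$ other than $0$ and $R^n$. Finitely many summands span a simplex when some basis of $R^n$ contains a basis of each of them. Rognes \cite{Rog} introduced this complex to describe the layers of his rank filtration of the algebraic $K$-theory spectrum:
\[
F_n\mathbf K(R)/F_{n-1}\mathbf K(R)\simeq \big(\Sigma^\infty\Sigma\CB_n(R)\big)_{h\GL_n(R)}.
\]
Its connectivity therefore controls how fast the filtration converges.

\begin{conjecture}[{Rognes \cite[Conjecture 12.3]{Rog}}]\label{Conj}
If $R$ is Euclidean or local, then $\CB_n(R)$ is $(2n-4)$-connected.
\end{conjecture}

Miller--Patzt--Wilson \cite{MPW}, building on work of Galatius--Kupers--Randal-Williams \cite{GKRW}, proved the conjecture for fields. Br\"uck--Miller--Piterman \cite{BMP} recently disproved it for fifteen Euclidean quadratic number rings. They asked for a replacement that still yields structural results on the high-dimensional cohomology of arithmetic groups \cite[Section 1.1]{BMP}.

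The central case $R=\Z$ is open for $n\geq5$, and there connectivity has been gained one degree at a time. The degrees $n-2$, $n-1$, and $n$ correspond to the generators of the Steinberg module (Ash--Rudolph \cite{AR}), its relations (Bykovski\u\i{} \cite{Byk}, Church--Putman \cite{CP}), and the relations among those (Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW}). The strongest bound we know of is due to Miller--Patzt--Putman \cite[Theorem D]{MPP}. It concerns the double Tits building $T_n^2(\Z)$, the complex of pairs of flags with a common basis, and states that it is $n$-connected for $n\geq4$.

We treat all further degrees at once, provided that the rank is large. Call $R$ a \emph{discrete Euclidean ring} if it is $\Z$ or the ring of integers of $\Q(\sqrt d)$ for $d\in\{-1,-2,-3,-7,-11\}$.

\begin{theorem}\label{ThmConn}
Let $R$ be a discrete Euclidean ring and let $c\geq 0$. Then $\CB_n(R)$ is $(n+c)$-connected for all sufficiently large $n$.
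\end{theorem}

It follows that $F_n\mathbf K(R)\to\mathbf K(R)$ is $(n+c)$-connected for large $n$. The rings with $d\in\{-2,-7,-11\}$ are among the counterexamples of \cite{BMP}, so Theorem \ref{ThmConn} is a form of the conjecture that survives them. It does not settle Conjecture \ref{Conj} for $\Z$. Our threshold for $n$ is effective, but it is a tower of exponentials of height linear in $c$.

For the function field analogue of $\Z$, the same method gives the full conjecture.

\begin{theorem}\label{ThmPoly}
Let $\F$ be a field and $n\geq2$. Then $\CB_n(\F[t])$ is $(2n-4)$-connected, and
\[
\widetilde H_{2n-3}(\CB_n(\F[t]))\cong\Ind_{\GL_n(\F)}^{\GL_n(\F[t])}\widetilde H_{2n-3}(\CB_n(\F)).
\]
\end{theorem}

\subsection{The determinant filtration and the proof strategy}

Let $V$ be a free $R$-module of rank $n$. The Steinberg module of $V$ has a resolution $C(V)$, due to Lee--Szczarba \cite{LS} and often called the sharbly complex. Its generators in degree $i$ are the sets of $n+i$ nonzero vectors of $V$ that have full rank. A vector $v$ in such a set is \emph{split} if $Rv$ has a complement in $V$ containing all the other vectors. Let $\overline C(V)$ be the quotient of $C(V)$ by the sets that have a split vector. The following theorem is the core of the paper.

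\begin{theorem}\label{ThmMain}
Let $R$ be a discrete Euclidean ring and let $g\geq0$. If $n$ is sufficiently large, then $H_i(\overline C(V))=0$ for all $i\leq g$.
\end{theorem}

We filter by the largest determinant of $n$ vectors in the set. In degree $0$ this is the method of Ash--Rudolph: a basis that does not generate $V$ is simplified by coning it off with a vector of $V$ whose coordinates are all less than $1$ in absolute value. Gunnells \cite{Gun} gave a reduction algorithm in a similar spirit in degree $1$. A null-homotopy through degree $g$ needs $g+1$ cone vectors at once, and these can span large determinants among themselves. Already a $4\times4$ matrix with entries $\pm\frac12$ can have determinant $1$.

We get around this in two steps. First, if $n$ is large, the pigeonhole principle provides many pairs of coordinates that nearly agree on all the vectors of interest. Coning off with the sum of the two corresponding basis vectors replaces one of these coordinates by their difference, and creates no larger determinant. This reduces the problem to \emph{sparse} sets, for which all but boundedly many coordinates are tiny. Second, a Dirichlet approximation argument gives cone vectors for sparse sets whose non-tiny coordinates occupy disjoint positions. Such vectors do not interfere with each other.

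\subsection{Steinberg modules}

Write $\St_n(R)$ for the top reduced homology of the Tits building of $R^n$. Concatenation of apartments makes these modules into an equivariant ring $\St(R)$, the Steinberg monoid of Miller--Nagpal--Patzt \cite{MNP}. The group $\Tor_i^{\St(R)}(\Z,\Z)_n$ records its generators ($i=1$), relations ($i=2$), and higher syzygies in rank $n$.

\begin{theorem}\label{ThmTor}
Let $R$ be a discrete Euclidean ring and let $i\geq0$. Then $\Tor_i^{\St(R)}(\Z,\Z)_n=0$ for all sufficiently large $n$.
\end{theorem}

By \cite[Theorem 6.3]{MPW}, this group is $\widetilde H_{n+i-3}(T^2_n(R))$. Since $T_n^2(\Z)$ is simply connected for $n\geq4$, it too is $(n+c)$-connected for large $n$.

Church--Farb--Putman \cite{CFP} conjectured that $H^{\binom n2-i}(\SL_n(\Z);\Q)=0$ for $n\geq i+2$. By Borel--Serre duality \cite{BS}, this group is $H_i(\SL_n(\Z);\St_n(\Z))\otimes\Q$. Deng \cite{Den} has announced a proof using automorphic forms, which gives no information on torsion. Integral vanishing for large $n$ was known for $i\leq2$; see \cite{LS,MNP} and \cite[Corollary E]{MPP}. We prove it for every $i$, and allow both a level and twisted coefficients.

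For a nonzero ideal $I\subseteq R$, let $\Gamma_0(n,I)$ and $\Gamma_1(n,I)$ be the groups of matrices in $\SL_n(R)$ whose last row is congruent modulo $I$ to $(0,\dots,0,*)$ and $(0,\dots,0,1)$, respectively. All tensor products are over $\Z$.

\begin{theorem}\label{ThmVanish}
Let $R$ be a discrete Euclidean ring, let $I\subseteq R$ be a nonzero ideal, and let $i,a,b\geq0$. Let $V=R^n$, and let $\Gamma$ be one of $\GL_n(R)$, $\SL_n(R)$, $\Gamma_0(n,I)$, $\Gamma_1(n,I)$. Then for all sufficiently large $n$,
\[
H_i\big(\Gamma;\St_n(R)\otimes V^{\otimes a}\otimes(V^*)^{\otimes b}\big)=0.
\]
In particular, $H_i(\SL_n(\Z);\St_n(\Z))=0$ for $n\gg i$.
\end{theorem}

Miller--Patzt--Putman pointed out that the last assertion would follow from the connectivity of $T^2_n(\Z)$ stated above; see the remarks after \cite[Theorem C]{MPP}. We give a different deduction that covers all cases.

\begin{remark}
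The Euclidean hypothesis cannot be dropped. Theorem \ref{ThmVanish} fails with $i=0$ for the rings of integers of $\Q(\sqrt d)$ with $d\in\{-43,-67,-163\}$, which are PIDs \cite[Theorem 1.3]{MPWY}.
\end{remark}

\begin{question}
Does Theorem \ref{ThmConn} hold for every Euclidean number ring? Can the threshold for $n$ be taken linear in $c$?
\end{question}

\subsection{Overview}

Section \ref{SecConfig} expresses the homology of $\CB_n(R)$ in terms of configurations of vectors and gives a criterion for coning off families of configurations. Section \ref{SecDet} proves Theorem \ref{ThmMain}. Section \ref{SecRognes} contains the proofs of Theorems \ref{ThmConn} and \ref{ThmPoly}, and Section \ref{SecSt} those of Theorems \ref{ThmTor} and \ref{ThmVanish}.

\section{Configurations of vectors}\label{SecConfig}

In this section $R$ is any PID, $K$ is its fraction field, and $V$ is a free $R$-module of rank $n\geq1$.

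A chain complex is \emph{$g$-acyclic} if its homology vanishes in degrees at most $g$. We use two standard facts without comment. A complex with an exhaustive, bounded below filtration is $g$-acyclic if its graded pieces are. For complexes of free abelian groups, the tensor product of a $g$-acyclic and a $g'$-acyclic complex is $(g+g'+1)$-acyclic.

\subsection{The Lee--Szczarba resolution}

\begin{definition}
A \emph{configuration} is a finite subset $S\subseteq V\setminus\{0\}$. It is a \emph{cell} if it spans $V\otimes_RK$, and then its \emph{degree} is $|S|-n$. A \emph{basis} is a cell of degree $0$. A basis is \emph{integral} if it generates $V$ over $R$. We abbreviate $S\cup\{v\}$ and $S\setminus\{v\}$ to $S\cup v$ and $S\setminus v$.
\end{definition}

Let $\bigwedge$ be the exterior algebra over $\Z$ with one free generator for each nonzero vector of $V$. Let $\partial$ be the graded derivation sending every generator to $1$. Up to sign, the nonzero monomials are the configurations, and $(\bigwedge,\partial)$ is the augmented chain complex of the full simplex on $V\setminus\{0\}$.

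\begin{definition}
A set $\cF$ of cells is \emph{convex} if $S\subseteq S'\subseteq S''$ and $S,S''\in\cF$ imply $S'\in\cF$. In this case, let $C(\cF)$ be the subquotient of $\bigwedge$ with basis $\cF$, graded by degree of cells. Its differential $d$ applies $\partial$ and discards the terms outside $\cF$. A subset $\cE\subseteq\cF$ is \emph{closed} if every member of $\cF$ contained in a member of $\cE$ lies in $\cE$. Then $C(\cE)$ is a subcomplex of $C(\cF)$ with quotient $C(\cF\setminus\cE)$.
\end{definition}

Write $C(V)$ for the complex of all cells.

\begin{proposition}[Lee--Szczarba \cite{LS}]\label{PropLS}
The complex $C(V)$ is a resolution of the Steinberg module $\St(V)$. The augmentation sends $v_1\wedge\dots\wedge v_n$ to the apartment class $[v_1,\dots,v_n]$.
\end{proposition}

Indeed, the full simplex is contractible, and by Quillen's fiber lemma \cite{Qui} the span map is a homotopy equivalence from the complex of non-spanning configurations to the Tits building.

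\subsection{Components and the common basis complex}

\begin{definition}
A configuration $S$ is \emph{decomposable} if $S\subseteq A\cup B$ for some decomposition $V=A\oplus B$ with $A,B\neq0$. Let $Q(V)$ be the complex of indecomposable cells. It is a quotient of $C(V)$.
\end{definition}

Let $S$ be a nonempty configuration, and let $W$ be the smallest summand of $V$ containing it. The endomorphisms $e$ of $W$ with $e(s)\in\{0,s\}$ for all $s\in S$ are commuting idempotents, and they form a finite Boolean algebra. Its atoms give the finest decomposition $W=V_1\oplus\dots\oplus V_m$ with $S\subseteq\bigcup V_j$. We call the $V_j$ the \emph{components} of $S$. The next lemma says that $Q$ freely generates $C$ under the wedge product; compare Ash--Miller--Patzt \cite{AMP}, where this product is studied.

\begin{lemma}\label{LemComp}
Filter $C(V)$ by the subcomplexes of cells with at least $m$ components. The associated graded is
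\[
\bigoplus_{\{V_1,\dots,V_m\}}Q(V_1)\otimes\dots\otimes Q(V_m),
\]
where the sum runs over unordered decompositions of $V$ into nonzero summands.
\end{lemma}

\begin{proof}
A cell with components $V_1,\dots,V_m$ is the same as a choice of an indecomposable cell in each $V_j$. Deleting a vector, if the result still spans, either keeps the components or strictly refines them.
\end{proof}

Let $\PD(V)$ be the poset of nonempty sets of proper nonzero summands of $V$ whose sum is direct and is a summand. Here $\sigma\leq\tau$ if each member of $\sigma$ lies in a member of $\tau$. Br\"uck--Piterman--Welker \cite{BPW} proved that $\PD(R^n)$ is naturally homotopy equivalent to $\CB_n(R)$; see also \cite[Theorem 2.8]{BMP}.

\begin{proposition}\label{PropModel}
Let $n\geq2$, and let $X(V)$ be the simplicial complex of nonempty decomposable configurations. Then $X(V)\simeq\CB_n(R)$, and there are equivariant isomorphisms
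\[
\widetilde H_{n+i-2}(\CB_n(R))\cong H_i(Q(R^n))\qquad\text{for all }i\in\Z.
\]
If $n\geq4$, then $\CB_n(R)$ is simply connected.
\end{proposition}

\begin{proof}
Send a simplex $S$ of $X(V)$ to its set of components, an element of $\PD(V)$. This set is at most $\tau$ exactly when $S\subseteq\bigcup_{A\in\tau}A$. So the map is order-preserving, and the preimage of $\PD(V)_{\leq\tau}$ is the face poset of a full simplex. Quillen's fiber lemma gives $X(V)\simeq\PD(V)$.

Every non-spanning configuration is decomposable. Hence $Q(V)$ is the chain complex of the full simplex relative to $X(V)$, shifted down by $n-1$. This gives the isomorphisms. If $n\geq4$, then $X(V)$ contains the $2$-skeleton of the full simplex.
\end{proof}

\begin{definition}
A vector $v$ of a cell $S$ is \emph{split} if some $\xi\in\Hom_R(V,R)$ satisfies $\xi(v)=1$ and vanishes on $S\setminus v$. A cell is \emph{reduced} if it has no split vector.
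\end{definition}

A cell containing a reduced cell is reduced. The complex of reduced cells is the quotient $\overline C(V)$ from the introduction.

\subsection{A coning lemma}

The next lemma is a form of the acyclic carrier argument in which the cone point may vary from cell to cell.

\begin{definition}
Let $\cF$ be a set of cells and $X$ a configuration. A nonzero vector $p$ is \emph{$\cF$-neutral for $X$} if, for every $U\subseteq X$, we have $U\in\cF$ if and only if $U\cup p\in\cF$.
\end{definition}

\begin{lemma}\label{LemCone}
Let $\cF$ be convex and let $\cE\subseteq\cF$ be closed. Suppose a nonzero vector $p(S)$ is assigned to each $S\in\cE$ of degree at most $g$. Assume that for every chain $S_0\subsetneq\dots\subsetneq S_r$ of such cells, with $r\geq0$, the vector $p(S_r)$ is $\cF$-neutral for
\[
S_0\cup\{p(S_0),\dots,p(S_{r-1})\}.
\]
Then $H_i(C(\cE))\to H_i(C(\cF))$ is zero for $i\leq g$.
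\end{lemma}

\begin{proof}
Applying the hypothesis to each initial segment of a chain, we find that for every $U\subseteq S_0$,
\begin{equation}\label{EqNeutral}
U\cup\{p(S_0),\dots,p(S_r)\}\in\cF\iff U\in\cF.
\end{equation}
For $S\in\cE$, write $\partial S=dS+eS$, where $eS$ collects the terms outside $\cF$. Define linear maps $h,f\colon C_{\leq g}(\cE)\to\bigwedge$ recursively by
\[
h(S)=p(S)\wedge\big(S-h(dS)\big),\qquad f(S)=p(S)\wedge\big(f(dS)-eS\big).
\]
We claim that $\partial h(S)=S-h(dS)+f(S)$. By induction on degree, $\partial h(dS)=dS+f(dS)$. Hence
\[
\partial h(S)=S-h(dS)-p(S)\wedge\big(dS+eS-dS-f(dS)\big),
\]
as claimed.

Both $h(S)$ and $f(S)$ are combinations of monomials $p(S_r)\wedge\dots\wedge p(S_0)\wedge U$ for chains ending in $S_r=S$. For $h(S)$ we have $U=S_0$. For $f(S)$ we have $U\subseteq S_0$ and $U\notin\cF$. By \eqref{EqNeutral}, all nonzero monomials of $h(S)$ lie in $\cF$, and none of those of $f(S)$ do. So $dh(S)+h(dS)=S$ in $C(\cF)$.
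\end{proof}

The cell displayed in Lemma \ref{LemCone} has degree at most $\deg S_0+r\leq\deg S_r\leq g$. Thus neutrality only needs to be checked on cells of degree at most $g$.

\section{The determinant filtration}\label{SecDet}

In this section we prove Theorem \ref{ThmMain}. We fix a discrete Euclidean ring $R$ and an integer $g\geq0$.

\subsection{Leading lattices and almost split vectors}

View $R$ as a lattice in $K_\infty=\mathbb R$ or $\mathbb C$. For $x$ in $K_\infty$ or $K_\infty/R$, let $\|x\|$ be the distance from $x$ to $R$. Nonzero elements of $R$ have absolute value at least $1$. Moreover,
\[
\|x\|\leq\rho:=\tfrac{10}{11}\qquad\text{for all }x\in K_\infty,
\]
since the largest of the six covering radii is $3/\sqrt{11}$.

\begin{notation}\label{NotConst}
Put $\eps=(1-\rho)/\big(4(g+1)^2\big)$. Choose $q$ such that the closed unit ball of $K_\infty$, and hence also $K_\infty/R$, is a union of $q$ sets of diameter at most $\eps$. Starting from $\ell_0=0$, define
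\[
\beta_k=q^{g+\ell_k}+3g+1,\qquad\tau_k=(g+1)(\beta_k+g),\qquad\ell_{k+1}=q^{\tau_k}+1.
\]
None of these numbers depends on $n$.
\end{notation}

We take determinants with respect to a fixed integral basis. The index in $V$ of the lattice $Rb$ spanned by a basis $b$ is $|\det b|$ if $R=\Z$, and $|\det b|^2$ otherwise. There are finitely many submodules of each finite index. List them in a sequence with nondecreasing index, and give them the resulting total order.

\begin{definition}
A cell $S$ is a \emph{$\Lambda$-cell} if $\Lambda$ is the last of the lattices $Rb$, as $b$ runs over the bases contained in $S$. A basis $b\subseteq S$ with $Rb=\Lambda$ is a \emph{leading basis}. Let $\cF_\Lambda$ be the set of reduced $\Lambda$-cells.
\end{definition}

The complex $\overline C(V)$ is filtered with graded pieces $C(\cF_\Lambda)$. We fix $\Lambda$ from now on. A subset of a $\Lambda$-cell is again a $\Lambda$-cell exactly when it contains a leading basis.

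Let $\Lambda^*=\Hom_R(\Lambda,R)$, and extend its elements $K$-linearly to $V\otimes_RK$. A leading basis $b$ of $S$ has coordinate functionals $\xi_v\in\Lambda^*$ for $v\in b$. For any set $b'$ of $n$ vectors,
\begin{equation}\label{EqMinor}
\frac{|\det b'|}{|\det b|}=\Big|\det\big(\xi_v(u)\big)_{u\in b'\setminus b,\ v\in b\setminus b'}\Big|.
\end{equation}
So all minors of the matrix $(\xi_v(u))_{u\in S\setminus b,\,v\in b}$ have absolute value at most $1$.

Choose subsets
\[
W_0\subseteq W_1\subseteq\dots\subseteq W_{g+1}\subseteq V/\Lambda\qquad\text{with}\qquad|W_k|=\min(\ell_k,|V/\Lambda|).
\]
For $\xi\in\Lambda^*$ and $w\in V/\Lambda$, the value $\xi(w)$ is well defined in $K_\infty/R$.

\begin{definition}
Let $0\leq k\leq g+1$. A functional $\xi\in\Lambda^*$ is \emph{$k$-small} on a configuration $U$ if
\[
|\xi(u)|\leq\eps\ \text{ for all }u\in U\qquad\text{and}\qquad\|\xi(w)\|\leq\eps\ \text{ for all }w\in W_k.
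\]
A vector $v$ of a $\Lambda$-cell $S$ is \emph{$k$-split} if some $\xi\in\Lambda^*$ with $\xi(v)=1$ is $k$-small on $S\setminus v$. We call $\xi$ a \emph{witness}. Let $P_k(S)$ be the set of $k$-split vectors. We call $S$ \emph{sparse} if $|P_k(S)|\geq n-\tau_k$ for all $0\leq k\leq g+1$.
\end{definition}

A functional that is $k$-small on $U$ vanishes on $U\cap\Lambda$, because its values there lie in $R$. We use this throughout.

\begin{lemma}\label{LemBasic}
Let $S$ be a $\Lambda$-cell with leading basis $b$.
\begin{enumerate}[(i)]
\item We have $P_k(S)\subseteq b$, and the witness of $v\in P_k(S)$ is $\xi_v$.
\item We have $P_0(S)\supseteq\dots\supseteq P_{g+1}(S)$, and every split vector lies in $P_{g+1}(S)$.
\item If $U\subseteq S$ is a $\Lambda$-cell, then $P_k(S)\subseteq P_k(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A witness for $v$ is nonzero and vanishes on $b\setminus v$. This gives (i). Part (ii) is immediate. Part (iii) follows from (i), applied to a leading basis of $U$.
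\end{proof}

\subsection{Reduction to sparse cells}

The goal of this subsection is to show that the homology of $C(\cF_\Lambda)$ in degrees at most $g$ is carried by sparse cells.

A \emph{circuit} is a minimal linearly dependent set. A \emph{coloop} of a set of vectors is an element outside the $K$-span of the others. For a configuration $S$, put
\[
S^\circ=S\cap\Lambda,\qquad Y(S)=S\setminus\Lambda,
\]
and let $Z(S)$ be the $K$-span of all circuits of $S^\circ$ with at least four elements. A coloop of $S^\circ$ does not lie in $Z(S)$. Every $k$-split vector of $S$ is a coloop of $S^\circ$.

\begin{definition}\label{DefPair}
A \emph{$k$-pair} in a $\Lambda$-cell $S$ consists of two linearly independent vectors $v,v'\in S^\circ\setminus P_k(S)$ with the following properties.
\begin{enumerate}[(a)]
\item Some $\eta\in\Lambda^*$ with $\eta(v)=1$ and $\eta(v')=-1$ is $k$-small on $S\setminus\{v,v'\}$.
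\item Each of $v$ and $v'$ is a coloop of $S^\circ$ or lies in $Z(S)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{LemPairsExist}
Let $S$ be a $\Lambda$-cell of degree at most $g$. Any $\beta_k$ elements of $S\setminus P_k(S)$ include a $k$-pair.
\end{lemma}

\begin{proof}
Choose a leading basis $b$. For each $u\in S^\circ\setminus b$, let $C_u$ be the unique circuit in $b\cup u$. From the given elements, discard those outside $b$, of which there are at most $g$. Then discard those lying in some $C_u$ with $|C_u|\leq3$, of which there are at most $2g$. More than $q^{g+\ell_k}$ elements remain. Each of them lies in some $C_u$ with $|C_u|\geq4$, or lies in no $C_u$ and is then a coloop of $S^\circ$. So each satisfies (b).

To each remaining $v$, attach the values $\xi_v(u)$ for $u\in S\setminus b$ and $\xi_v(w)$ for $w\in W_k$. These are at most $g$ points of the unit ball and at most $\ell_k$ points of $K_\infty/R$. By the pigeonhole principle, there are two elements $v\neq v'$ whose corresponding values are all within $\eps$. Take $\eta=\xi_v-\xi_{v'}$.
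\end{proof}

\begin{lemma}\label{LemSum}
Let $v,v'$ be a $k$-pair in a $\Lambda$-cell $S$ of degree at most $g$, and let $p=v+v'$. Let $U\subseteq S$ contain $v$ and $v'$.
\begin{enumerate}[(i)]
\item $U\cup p$ is a $\Lambda$-cell if and only if $U$ is.
\item $Y(U\cup p)=Y(U)$ and $Z(U\cup p)=Z(U)$.
\item If $U$ is a $\Lambda$-cell, then any split or $j$-split vector of $U$ other than $v$ and $v'$ remains so in $U\cup p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta$ be as in Definition \ref{DefPair}. Note that $\eta(p)=0$.

(i) Let $b\subseteq U\cup p$ be a basis containing $p$. If $b$ contains one of $v,v'$, then exchanging $p$ for the other one gives a basis in $U$ that spans the same lattice. Suppose $b$ contains neither, and write $v=\sum_{u\in b}c_uu$. Then $1=\sum c_u\eta(u)$. Only vectors $u\in Y(S)$ contribute to this sum. There are at most $g$ of them, and each has $|\eta(u)|\leq\eps$. Since $g\eps<1$, one of them has $|c_u|>1$. Exchanging this $u$ for $v$ gives a basis of strictly larger determinant that contains $p$ and $v$, and the first case applies to it. So adding $p$ does not change the last lattice.

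(ii) The first equality holds since $p\in\Lambda$. Let $C\subseteq U^\circ\cup p$ be a circuit with $p\in C$ and $|C|\geq4$. As $\eta$ vanishes on $C\setminus\{v,v'\}$, the circuit contains both or neither of $v,v'$. It cannot contain both, since $\{v,v',p\}$ is dependent. Let $C'=(C\setminus p)\cup\{v,v'\}$. Applying $\eta$ shows that any linear relation on $C'$ has equal coefficients at $v$ and $v'$, so it comes from a relation on $C$. Hence $C'$ is a circuit of $U^\circ$, and $C$ lies in its span.

(iii) The relevant functional vanishes on $v$ and $v'$, and so on $p$.
\end{proof}

For $0\leq k\leq g+2$, let
\[
\cE_k=\{S\in\cF_\Lambda\ :\ |P_j(S)|\geq n-\tau_j\text{ for all }k\leq j\leq g+1\}.
\]
These sets are closed in $\cF_\Lambda$ by Lemma \ref{LemBasic}(iii). We have $\cE_{g+2}=\cF_\Lambda$, and $\cE_0$ is the set of sparse cells in $\cF_\Lambda$.

Fix $k\leq g+1$. On passing from a $\Lambda$-cell to a smaller one, $Y$ and $Z$ can only shrink and $P_k$ can only grow. We can therefore filter $C(\cE_{k+1})/C(\cE_k)$ by the integer $|Y(S)|+\dim Z(S)-|P_k(S)|\geq-n$. The graded pieces are direct sums of complexes $C(\cG)$, where
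\begin{equation}\label{EqG}
\cG=\{S\in\cE_{k+1}\ :\ Y(S)=Y,\ Z(S)=Z,\ P_k(S)=P\}
\end{equation}
for fixed $Y$, $Z$, and $P$ with $|P|<n-\tau_k$.

\begin{lemma}\label{LemPairNeutral}
Let $v,v'$ be a $k$-pair in a cell $S\in\cG$ of degree at most $g$, and let $p=v+v'$.
\begin{enumerate}[(i)]
\item The vectors $v,v'$ form a $k$-pair in every $U\in\cG$ with $U\subseteq S$.
\item The vector $p$ is $\cG$-neutral for $S$.
\item Every $k$-pair in $S$ disjoint from $\{v,v'\}$ is a $k$-pair in $S\cup p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that every $X\in\cG$ with $X\subseteq S\cup p$ contains both $v$ and $v'$. The functional $\eta$ is $k$-small on $X\setminus\{v,v'\}$ and cannot vanish on a leading basis of $X$. So $X$ contains at least one of the two vectors. If it contained only one, then $\eta$ or $-\eta$ would show that this vector lies in $P_k(X)=P=P_k(S)$, a contradiction. Part (i) follows.

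(ii) Let $U\subseteq S$, and suppose first that $U\in\cG$. By Lemma \ref{LemSum}, $U\cup p$ is a $\Lambda$-cell with the same $Y$ and $Z$. It is reduced because it contains $U$. For $j\geq k$ we have $v,v'\notin P_j(U)$, so $P_j(U\cup p)=P_j(U)$ by Lemmas \ref{LemSum}(iii) and \ref{LemBasic}(iii). Hence $U\cup p\in\cG$.

Conversely, suppose that $U\cup p\in\cG$. Then $v,v'\in U$. By Lemma \ref{LemSum}, $U$ is a $\Lambda$-cell with $Y(U)=Y$ and $Z(U)=Z$. We claim that $v\notin P_k(U)$. Otherwise $v$ is a coloop of $U^\circ$, so $v\notin Z$. By Definition \ref{DefPair}(b), $v$ is then a coloop of $S^\circ$, so $U^\circ\setminus v$ and $S^\circ\setminus v$ span the same hyperplane. The witness of $v$ in $U$ therefore vanishes on $S^\circ\setminus v$. Since $Y(S)=Y(U)$, it is also a witness in $S$, which contradicts $v\notin P$. In the same way $v'\notin P_k(U)$.

Lemma \ref{LemSum}(iii) now shows that $P_k(U)=P_k(U\cup p)=P$. It also shows that $U$ is reduced, since $U\cup p$ is. Finally, $U\in\cE_{k+1}$ because $U\subseteq S$ and $\cE_{k+1}$ is closed in $\cF_\Lambda$. Thus $U\in\cG$.

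(iii) By (ii), adding $p$ to $S$ changes neither $P_k$ nor $Z$. The functional attached to the other pair vanishes on $v$ and $v'$, and so on $p$. A coloop of $S^\circ$ other than $v,v'$ remains a coloop of $S^\circ\cup p$.
\end{proof}

\begin{proposition}\label{PropSparse}
The map $H_i(C(\cE_0))\to H_i(C(\cF_\Lambda))$ is surjective for $i\leq g$.
\end{proposition}

\begin{proof}
It suffices to show that $C(\cG)$ is $g$-acyclic for each family $\cG$ as in \eqref{EqG}. We apply Lemma \ref{LemCone} with $\cE=\cF=\cG$.

Fix a total order on $V$. Let $S\in\cG$ have degree $j\leq g$, and list $S\setminus P$ in increasing order. This list has more than $\tau_k$ entries. By Lemma \ref{LemPairsExist}, we may choose a $k$-pair among the entries in positions
\[
j(\beta_k+g)+1,\ \dots,\ j(\beta_k+g)+\beta_k.
\]
Let $p(S)$ be the sum of this pair.

Consider a chain $S_0\subsetneq\dots\subsetneq S_r$ in $\cG$ with $\deg S_r\leq g$. On passing to a larger cell of the chain, the position of a vector increases by at most $g$. So the chosen pairs are disjoint from each other. By Lemma \ref{LemPairNeutral}(i), they are all $k$-pairs in $S_0$. Add their sums to $S_0$ one at a time. By parts (ii) and (iii) of that lemma, each sum is neutral for the cell built so far, the enlarged cell lies in $\cG$, and the remaining pairs are $k$-pairs in it. This is the hypothesis of Lemma \ref{LemCone}.
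\end{proof}

\subsection{Coning off sparse cells}

In this subsection we assume that $|V/\Lambda|\geq\ell_{g+1}$, so that $|W_k|=\ell_k$ for all $k$.

\begin{lemma}\label{LemDirichlet}
Let $S\in\cE_0$ have degree $j\leq g$. There is a vector $p(S)\in V\setminus\Lambda$ with the following properties.
\begin{enumerate}[(i)]
\item Its class in $V/\Lambda$ is a difference of two elements of $W_{j+1}$.
\item For every leading basis $b$ of $S$,
\[
|\xi_v(p(S))|\leq
\begin{cases}
\rho&\text{if }v\in P_j(S),\\
(g+1)\eps&\text{if }v\in b\setminus P_j(S).
\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose one leading basis $b$. We have $|b\setminus P_j(S)|\leq\tau_j$ and $|W_{j+1}|>q^{\tau_j}$. So there are distinct $w,w'\in W_{j+1}$ with $\|\xi_v(w-w')\|\leq\eps$ for all $v\in b\setminus P_j(S)$. Let $p=p(S)$ be a representative of $w-w'$ with $|\xi_v(p)|=\|\xi_v(w-w')\|$ for all $v\in b$.

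Now let $b'$ be any leading basis, with coordinate functionals $\xi'_y$. If $y\in P_j(S)$, then $\xi'_y=\xi_y$ by Lemma \ref{LemBasic}(i), so $|\xi'_y(p)|\leq\rho$. If $y\in b'\setminus P_j(S)$, write
\[
\xi'_y(p)=\sum_{v\in b}\xi_v(p)\,\xi'_y(v).
\]
The terms with $v\in b'\setminus y$ vanish, and these include all terms with $v\in P_j(S)$. At most $g+1$ terms remain. In each of them $|\xi_v(p)|\leq\eps$ and $|\xi'_y(v)|\leq1$.
\end{proof}

\begin{proposition}\label{PropCone}
The map $H_i(C(\cE_0))\to H_i(C(\cF_\Lambda))$ is zero for $i\leq g$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{LemCone} for the vectors of Lemma \ref{LemDirichlet}, by induction on the length of the chain $S_0\subsetneq\dots\subsetneq S_r$. Put
\[
X=S_0\cup\{p(S_0),\dots,p(S_{r-1})\},\qquad p=p(S_r),\qquad j=\deg S_r,\qquad P=P_j(S_r).
\]
By induction, $X\in\cF_\Lambda$. Let $b$ be a leading basis of $S_0$. It is also a leading basis of $X$ and of every $S_l$. The matrix $M=(\xi_v(u))_{u\in X\setminus b,\,v\in b}$ has at most $g$ rows, and all its minors have absolute value at most $1$.

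We claim that the entries of $M$ in a column $v\in P$ have absolute value at most $2\eps$. The functional $\xi_v$ is $j$-small on $S_r\setminus v$, which handles the rows $u\in S_0\setminus b$. Let $u=p(S_l)$ with $l<r$. Since $\deg S_l<j$, the class of $u$ is a difference of two elements of $W_j$. So $\xi_v(u)$ is within $2\eps$ of an element of $R$. Also $|\xi_v(u)|\leq\rho$ by Lemma \ref{LemDirichlet}(ii). As $\rho+2\eps<1$, that element of $R$ is $0$, and the claim follows. By expanding along such a column, we see that any minor of $M$ using a column in $P$ has absolute value at most $2g\eps$.

Let $b'\subseteq X\cup p$ be a basis containing $p$, and put $J=b\setminus b'$, so that $|J|\leq g+1$. Expanding \eqref{EqMinor} along the row of $p$ gives
\[
\frac{|\det b'|}{|\det b|}\leq\sum_{v\in J}|\xi_v(p)|\,|m_v|,
\]
where $m_v$ is a minor of $M$ with columns $J\setminus v$, and the empty minor is $1$. If $v\notin P$, the corresponding term is at most $(g+1)\eps$. If $J\setminus v$ meets $P$, it is at most $2g\eps$. The only other possibility is $J\cap P=\{v\}$. This happens for at most one $v$, and that term is at most $\rho$. Therefore
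\begin{equation}\label{EqDrop}
\frac{|\det b'|}{|\det b|}\leq\rho+2(g+1)^2\eps<1.
\end{equation}

Thus $X\cup p$ is a $\Lambda$-cell whose leading bases all avoid $p$. So for $U\subseteq X$, the set $U\cup p$ is a $\Lambda$-cell if and only if $U$ is. Assume that both are. If $U$ is reduced, then so is $U\cup p$. Suppose instead that $v$ is split in $U$, with functional $\xi\colon V\to R$. Then $\xi$ is a coordinate functional of a leading basis of $U$. Replacing $v$ by $p$ in that basis multiplies the determinant by $\xi(p)$, so $|\xi(p)|<1$ by \eqref{EqDrop}. Since $\xi(p)\in R$, it is zero, and $v$ is split in $U\cup p$. This proves that $p$ is $\cF_\Lambda$-neutral for $X$.
\end{proof}

\subsection{Proof of the acyclicity theorem}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $n>\tau_{g+1}$. It suffices to show that $C(\cF_\Lambda)$ is $g$-acyclic for each $\Lambda$. If $|V/\Lambda|\geq\ell_{g+1}$, this follows from Propositions \ref{PropSparse} and \ref{PropCone}.

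Otherwise $W_{g+1}=V/\Lambda$. Let $v$ be a $(g+1)$-split vector of a $\Lambda$-cell $S$, with witness $\xi$. The image of $\xi(V)$ in $K_\infty/R$ is a subgroup contained in the closed $\eps$-ball about $0$. This subgroup is trivial, because any $x\in K_\infty$ with $0<|x|\leq\eps$ has an integer multiple $x'$ with $\eps<|x'|=\|x'\|\leq2\eps$. So $\xi(V)\subseteq R$. It follows that $\xi$ vanishes on $S\setminus v$, and $v$ is split.

Hence $P_{g+1}(S)$ is empty for all $S\in\cF_\Lambda$. Since $n>\tau_{g+1}$, the set $\cE_0$ is empty. Proposition \ref{PropSparse} now shows that $C(\cF_\Lambda)$ is $g$-acyclic.
\end{proof}

\section{Connectivity of the common basis complex}\label{SecRognes}

In this section we deduce Theorem \ref{ThmConn} from Theorem \ref{ThmMain}, and then prove Theorem \ref{ThmPoly}.

\subsection{Discrete Euclidean rings}

Ash--Rudolph \cite{AR} proved that for Euclidean $R$, the module $\St(V)$ is generated by the apartment classes of integral bases. Consequently,
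\begin{equation}\label{EqAR}
H_0(\overline C(V))=0\ \text{ for }n\geq1,\qquad H_0(Q(V))=0\ \text{ for }n\geq2.
\end{equation}

\begin{theorem}\label{ThmQ}
Let $R$ be a discrete Euclidean ring. For each $i\geq0$ there is an $N_i\geq2$ such that $Q(V)$ is $i$-acyclic whenever $n\geq N_i$.
\end{theorem}

\begin{proof}
Take $N_0=2$, and let $i\geq1$. Write $\overline Q(V)$ for the complex of cells that are both reduced and indecomposable. It equals $Q(V)$ if $n\geq2$, and it is $0$-acyclic in every rank by \eqref{EqAR}.

A cell is reduced exactly when its intersection with each component is reduced. As in Lemma \ref{LemComp}, the kernel $D$ of $\overline C(V)\to\overline Q(V)$ therefore has a finite filtration whose graded pieces are sums of complexes
\[
\overline Q(V_1)\otimes\dots\otimes\overline Q(V_m),\qquad V=V_1\oplus\dots\oplus V_m,\quad m\geq2.
\]
If $m\geq i$, such a complex is $(i-1)$-acyclic because each factor is $0$-acyclic. If $m<i$ and $n\geq iN_{i-1}$, then some $V_j$ has rank at least $N_{i-1}$, and the complex is $(i-1)$-acyclic by induction. So $D$ is $(i-1)$-acyclic for large $n$. By Theorem \ref{ThmMain}, $\overline C(V)$ is $i$-acyclic for large $n$. The long exact sequence in homology shows that $\overline Q(V)=Q(V)$ is then $i$-acyclic.
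\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConn}]
Let $n\geq\max(4,N_{c+2})$. By Proposition \ref{PropModel} and Theorem \ref{ThmQ}, the complex $\CB_n(R)$ is simply connected and its reduced homology vanishes through degree $n+c$. Apply the Hurewicz theorem.
\end{proof}

\subsection{Polynomial rings}

Over $\F[t]$ the absolute value is non-archimedean. Cone vectors then cannot interfere, and no reduction to sparse cells is needed.

\begin{proof}[Proof of Theorem \ref{ThmPoly}]
Let $R=\F[t]$, and let $\cO\subseteq\F(t)$ be the local ring of rational functions of degree at most $0$. For a cell $S$, let $\delta(S)$ be the largest degree of $\det b$ over the bases $b\subseteq S$. By Cramer's rule, any basis attaining this maximum is a basis of the $\cO$-span of $S$. So if we filter $C(V)$ by $\delta$, the graded pieces are sums of complexes $C(\cF_M)$, where $\cF_M$ is the set of cells with a given $\cO$-span $M$.

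Suppose $M=\cO b$ for a basis $b$ with $\delta(b)>0$. Choose a vector in $V\setminus Rb$ and subtract the polynomial parts of its coordinates with respect to $b$. This gives a nonzero vector $p\in V\cap t^{-1}M$. By Nakayama's lemma, $p$ is $\cF_M$-neutral for every configuration. So $C(\cF_M)$ is acyclic by Lemma \ref{LemCone}.

Let $C^0(V)\subseteq C(V)$ and $Q^0(V)\subseteq Q(V)$ be spanned by the cells with $\delta=0$. We have shown that the first inclusion is a quasi-isomorphism. Since $\delta$ is additive over components, Lemma \ref{LemComp} also holds for $C^0$ and $Q^0$. By induction on the rank and the five lemma, the second inclusion is a quasi-isomorphism.

A cell has $\delta=0$ exactly when its $\F$-span $V_0$ satisfies $V_0\otimes_\F R=V$. Such a cell is decomposable in $V$ if and only if it is decomposable in $V_0$, since the idempotents defining its components preserve $V_0$. The group $\GL_n(R)$ permutes these subspaces $V_0$ transitively, with stabilizer $\GL_n(\F)$. Thus
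\[
Q^0(R^n)\cong\Ind_{\GL_n(\F)}^{\GL_n(R)}Q(\F^n).
\]
By Proposition \ref{PropModel}, the reduced homology of $\CB_n(R)$ is induced from that of $\CB_n(\F)$. The latter complex is $(2n-4)$-connected by Miller--Patzt--Wilson \cite[Theorem 1.2]{MPW}.

It remains to check simple connectivity when $n=3$. In that case $X(V)$ contains the $1$-skeleton of the full simplex, so it suffices to contract the boundary of each triangle. Non-spanning triples and integral bases are simplices of $X(V)$. For any other basis $b$, take $p$ as above. Each of the three other faces of the tetrahedron $b\cup p$ is non-spanning or has smaller $\delta$. We conclude by induction on $\delta$.
\end{proof}

\section{Syzygies and homology of Steinberg modules}\label{SecSt}

In this section $R$ is a discrete Euclidean ring. We derive Theorems \ref{ThmTor} and \ref{ThmVanish} from Theorem \ref{ThmQ}.

Given a decomposition $V=A_1\oplus\dots\oplus A_s$, let $C(A_1,\dots,A_s)\subseteq C(V)$ be the subcomplex of cells contained in $A_1\cup\dots\cup A_s$. A cell belongs to it exactly when each $A_j$ is a sum of components of the cell. By Proposition \ref{PropLS} and the K\"unneth theorem, this subcomplex is a resolution of
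\[
\St(A_1,\dots,A_s):=H_0(C(A_1,\dots,A_s))\cong\St(A_1)\otimes\dots\otimes\St(A_s),
\]
where $\St(0)=\Z$. Merging two summands gives an inclusion of subcomplexes, which induces concatenation of apartments.

\subsection{Syzygies of the Steinberg monoid}

\begin{proof}[Proof of Theorem \ref{ThmTor}]
The groups $\Tor_*^{\St(R)}(\Z,\Z)_n$ are the homology of the reduced bar complex; see \cite{MNP}. Its term in degree $s$ is the sum of the modules $\St(A_1,\dots,A_s)$ over ordered decompositions of $V$ into nonzero summands. Its differential is the alternating sum of the maps merging adjacent summands.

Replace each term by its resolution $C(A_1,\dots,A_s)$, and filter the total complex by the number of components of a cell. The associated graded is
\[
\bigoplus_{\{V_1,\dots,V_m\}}Q(V_1)\otimes\dots\otimes Q(V_m)\otimes O_m,
\]
where $O_m$ has a generator in degree $s$ for each ordered partition of $\{1,\dots,m\}$ into $s$ nonempty blocks. The complex $O_m$ is the augmented chain complex of the barycentric subdivision of $\partial\Delta^{m-1}$, shifted up by $2$. So it is $(m-1)$-acyclic, and the summands with $m>i$ are $i$-acyclic. If $m\leq i$ and $n\geq iN_i$, then some factor $Q(V_j)$ is $i$-acyclic by Theorem \ref{ThmQ}.
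\end{proof}

\subsection{Integral homological vanishing}

Fix a nonzero ideal $I\subseteq R$ and an integer $w\geq0$. By a \emph{coefficient system} we mean one of the assignments
\[
M(V)=\Z[\Hom_R(V,R/I)]\otimes V^{\otimes a}\otimes(V^*)^{\otimes b},\qquad a+b\leq w.
\]
As a representation of $\GL(A)\times\GL(B)$, the group $M(A\oplus B)$ is a direct sum of groups $M'(A)\otimes M''(B)$ for coefficient systems $M'$ and $M''$. Put $r=|R/I|+w+3$. The first lemma adapts the argument of Lee--Szczarba \cite{LS} for trivial coefficients.

\begin{lemma}\label{LemH0}
If $n\geq r$, then $H_0(\SL(V);\St(V)\otimes M(V))=0$ for every coefficient system $M$.
\end{lemma}

\begin{proof}
By Ash--Rudolph, the group is generated by classes $x=[v_1,\dots,v_n]\otimes f\otimes\mu$. Here the $v_j$ form an integral basis, $f\in\Hom_R(V,R/I)$, and $\mu$ is a tensor product of multiples of the vectors $v_j$ and their duals. At least $|R/I|+3$ indices do not occur in $\mu$. After reordering, we may assume that $1,2,3,4$ are among them, that $f(v_1)=f(v_2)$, and that $f(v_3)=f(v_4)$. Apply the relation
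\begin{equation}\label{EqManin}
[u,v,\dots]=[u,v-u,\dots]+[u-v,v,\dots]
\end{equation}
to both pairs. This writes $x$ as a sum of generators $y$ of the same form, each having two basis vectors $u,v\in\ker f$ whose indices do not occur in $\mu$. Now apply \eqref{EqManin} to these $u$ and $v$. Both resulting terms are images of $y$ under elementary matrices that fix $f$ and $\mu$. So $y=2y$ in the coinvariants, and $y=0$.
\end{proof}

Define a chain complex $L(V)$ by
\[
L_s(V)=\bigoplus_{(\{A_1,\dots,A_s\},B)}\St(A_1,\dots,A_s,B)\otimes\mathrm{or}\{A_1,\dots,A_s\}.
\]
The sum runs over decompositions $V=A_1\oplus\dots\oplus A_s\oplus B$ with each $A_j$ of rank $r$, and $\mathrm{or}$ denotes the orientation module of a finite set. The differential is the alternating sum of the maps merging one $A_j$ into $B$. In particular, $L_0(V)=\St(V)$.

\begin{lemma}\label{LemL}
If $n\geq r(ri+1)+iN_i$, then $L(V)$ is $i$-acyclic.
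\end{lemma}

\begin{proof}
Resolve and filter as in the proof of Theorem \ref{ThmTor}. The graded pieces are sums of complexes
\[
Q(V_1)\otimes\dots\otimes Q(V_m)\otimes\widetilde C_{*-1}(\Sigma).
\]
Here $\Sigma$ is the flag complex whose vertices are the subsets $J\subseteq\{1,\dots,m\}$ with $\sum_{j\in J}\rank V_j=r$, and whose simplices are the sets of pairwise disjoint vertices.

Suppose that at least $r(ri+1)$ of the $V_j$ have rank $1$. Choose $ri+1$ pairwise disjoint vertices of $\Sigma$. Every intersection of their closed stars is the star of a simplex, so the union of these stars is contractible. A simplex with at most $i$ vertices involves at most $ri$ indices, so it lies in one of the stars. Hence $\widetilde C_{*-1}(\Sigma)$ is $i$-acyclic.

Otherwise, either more than $i$ of the $V_j$ have rank at least $2$, or one of them has rank at least $N_i$. Then $\bigotimes_jQ(V_j)$ is $i$-acyclic, by \eqref{EqAR} in the first case and by Theorem \ref{ThmQ} in the second.
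\end{proof}

\begin{theorem}\label{ThmCoeff}
Let $i\geq0$. For all sufficiently large $n$ and every coefficient system $M$,
\[
H_i(\SL(V);\St(V)\otimes M(V))=0.
\]
\end{theorem}

\begin{proof}
We use strong induction on $i$. The case $i=0$ is Lemma \ref{LemH0}. Let $n$ be large. By Lemma \ref{LemL}, the hyperhomology spectral sequence
\[
E^1_{s,t}=H_t(\SL(V);L_s(V)\otimes M(V))
\]
has $E^\infty_{0,i}=0$. The group in the theorem is $E^1_{0,i}$. So it suffices to show that $E^1_{s,t}=0$ for $1\leq s\leq i+1$ and $t\leq i$.

By Shapiro's lemma, $E^1_{s,t}$ is a sum of homology groups of stabilizers of data $(\{A_1,\dots,A_s\},B)$. Such a stabilizer has the normal subgroup
\[
G=\SL(A_1)\times\dots\times\SL(A_s)\times\SL(B).
\]
By the Hochschild--Serre spectral sequence, it is enough to show that the homology of $G$ with coefficients in $\St(A_1,\dots,A_s,B)\otimes M(V)$ vanishes through degree $i$. This homology is computed by a direct sum of complexes
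\[
\bigotimes_{j=1}^sC_*\big(\SL(A_j);\St(A_j)\otimes M_j(A_j)\big)\ \otimes\ C_*\big(\SL(B);\St(B)\otimes M'(B)\big),
\]
where the $M_j$ and $M'$ are coefficient systems. The first $s$ factors are $0$-acyclic by Lemma \ref{LemH0}. The last is $(i-1)$-acyclic by induction, since $\rank B\geq n-(i+1)r$ is large. As $s\geq1$, the product is $i$-acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmVanish}]
Take $w=a+b$. The group $\Gamma_1(n,I)$ is the stabilizer in $\SL_n(R)$ of the last coordinate $R^n\to R/I$. So $\Z[\SL_n(R)/\Gamma_1(n,I)]$ is a direct summand of the permutation module $\Z[\Hom_R(R^n,R/I)]$. Shapiro's lemma and Theorem \ref{ThmCoeff} give the result for $\Gamma_1(n,I)$, and the case $I=R$ gives it for $\SL_n(R)$. These two groups are normal in $\Gamma_0(n,I)$ and $\GL_n(R)$, respectively. The remaining cases follow from the Hochschild--Serre spectral sequence.
\end{proof}

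\end{document}
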